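\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Qt}{\widetilde{\mathbb Q}}
\newcommand{\Mb}{\mathbb M}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Gc}{\mathcal G}
\newcommand{\eps}{\epsilon}
\newcommand{\size}{\operatorname{size}}
\newcommand{\dist}{\operatorname{dist}}
\def\ER{Erd\H{o}s--R\'enyi }
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Statistical and computational transitions for detecting correlated stochastic block models by reduction to a single graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
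\maketitle

\begin{abstract}
Take a sparse stochastic block model with $k$ symmetric communities, average degree $\lambda$ and divergence parameter $\eps$. Subsample it twice with probability $s$ and relabel one copy at random. Chen, Ding, Gong and Li located the low-degree threshold for distinguishing this pair from independent \ER graphs at $s=\min\{\sqrt\alpha,\frac1{\lambda\eps^2}\}$, where $\alpha\approx0.338$ is Otter's constant, and left the information-theoretic threshold open.

We prove that for $s<\min\{\sqrt\alpha,\lambda^{-1/2}\}$, \emph{every} test for the pair can be converted, with subexponential overhead, into a test for a single block model of almost the same degree. This has three consequences. First, for every $k$ the information-theoretic threshold is $\min\{d_*/\lambda,\sqrt\alpha,\lambda^{-1/2}\}$, where $d_*$ is the critical degree of a single graph. Second, the subexponential Kesten--Stigum conjecture for a single graph implies that the low-degree threshold is the threshold for all polynomial-time algorithms whenever $\lambda\notin(\alpha^{-1},\eps^{-4})$. Third, under the same conjecture, testing correlated against independent block models with many communities has a statistical--computational gap that ends exactly at $\sqrt\alpha$. The main tool turns a low-degree bound into an error amplification procedure for arbitrary tests, after which a reduction may get $n^{1-\delta}$ edges wrong.
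\end{abstract}

\tableofcontents

\section{Introduction}

We study the following two models. The parameters $k\ge2$, $\lambda>0$ and $\eps,s\in(0,1)$ are fixed as $n\to\infty$. For $a,a'\in[k]$, put $\omega(a,a')=k\mathbf 1_{\{a=a'\}}-1$ and $w=1+\eps\omega$.

\begin{defn}[Stochastic block model]
For $d>0$ and $\sigma\in[k]^n$, let $\Sc_\sigma(d)$ be the law of the graph on $[n]$ in which each pair $\{u,v\}$ is an edge independently with probability $d\,w(\sigma_u,\sigma_v)/n$. The block model $\Sc(d)$ is the average of $\Sc_\sigma(d)$ over uniform $\sigma$. We write $\Gc(d)$ for the \ER law with edge probability $d/n$.
\end{defn}

\begin{defn}[Correlated stochastic block models]
Draw $G\sim\Sc(\lambda)$. Form two subgraphs independently, each keeping every edge of $G$ with probability $s$. Let $A$ be the first, and let $B$ be the image of the second under an independent uniform permutation $\pi$. The law of $(A,B)$ is denoted by $\Pb$.
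\end{defn}

There are two natural null hypotheses: $\Qb=\Gc(\lambda s)^{\otimes2}$ and $\Qt=\Sc(\lambda s)^{\otimes2}$. A sequence of tests \emph{strongly distinguishes} two laws if the sum of its two error probabilities tends to zero along some infinite set of values of $n$.

The statistical question for one graph is governed by the weak recovery threshold $d_*=d_*(k,\eps)\le\eps^{-2}$. Mossel, Sly and Sohn \cite[Theorem~1.1]{MSS24} proved that
\begin{equation}\label{eq-single}
\begin{gathered}
\Sc(d)\text{ and }\Gc(d)\text{ are mutually contiguous if }d<d_*,\\
\text{and can be strongly distinguished if }d>d_*.
\end{gathered}
\end{equation}
For the pair, Chen, Ding, Gong and Li \cite{CDGL24} gave a polynomial-time test for $\Pb$ against $\Qb$ when $s>\min\{\sqrt\alpha,\frac1{\lambda\eps^2}\}$. Here $\alpha\approx0.338$ is Otter's constant: there are $\alpha^{-j+o(j)}$ unlabeled trees with $j$ edges \cite{Otter48}. Below this value they showed that polynomials of degree $n^{o(1)}$ cannot strongly separate a modification of $\Pb$ from $\Qb$. They asked for the information-theoretic threshold \cite[Remark~1.4]{CDGL24}. Our first result answers this question.

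\begin{thm}[Information-theoretic threshold]\label{thm-IT}
Let $s_*=\min\{d_*/\lambda,\sqrt\alpha,\lambda^{-1/2}\}$.
\begin{enumerate}
\item[(1)] If $s>s_*$, then $\Pb$ and $\Qb$ can be strongly distinguished.
\item[(2)] If $s<s_*$, then $\Pb$ is contiguous to $\Qb$, so they cannot be strongly distinguished.
\end{enumerate}
\end{thm}

Our second result concerns arbitrary algorithms. Call a sequence of tests \emph{subexponential} if it has Boolean circuits of size at most $\exp(n^{1-\delta})$ for some $\delta>0$. We use the following form of the prediction of \cite{DKMZ11}. It involves one graph, no hidden permutation and no Otter's constant.

\begin{conj}[Kesten--Stigum conjecture]\label{conj}
For every $k\ge2$, $\eps\in(0,1)$ and $d<\eps^{-2}$, no subexponential test strongly distinguishes $\Sc(d)$ from $\Gc(d)$.
\end{conj}

\begin{thm}[Computational threshold]\label{thm-comp}
Assume Conjecture~\ref{conj}. If $s<\min\{\sqrt\alpha,\frac1{\lambda\eps^2},\lambda^{-1/2}\}$, then no subexponential test strongly distinguishes $\Pb$ from $\Qb$. Hence the polynomial-time threshold is exactly $\min\{\sqrt\alpha,\frac1{\lambda\eps^2}\}$ whenever $\lambda\le\alpha^{-1}$ or $\lambda\ge\eps^{-4}$. For $\eps\ge\alpha^{1/4}\approx0.763$, this covers every $\lambda$.
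\end{thm}

Against the null $\Qt$, neither graph alone carries any information, and only the correlation can be detected. For this problem Otter's threshold turns out to be a computational barrier that is not a statistical one.

\begin{thm}[A gap ending at Otter's threshold]\label{thm-gap}
Suppose that $\lambda s^2<1$ and $\eps^2\lambda s<1$.
\begin{enumerate}
\item[(1)] If $s>\sqrt\alpha$, a polynomial-time test strongly distinguishes $\Pb$ from $\Qt$.
\item[(2)] If $s<\sqrt\alpha$ and Conjecture~\ref{conj} holds, no subexponential test does so.
\item[(3)] If $\eps\lambda s>1$ and $k\ge k_0(\lambda,\eps,s)$, a computationally unbounded test does so.
\end{enumerate}
\end{thm}

For example, take $\lambda=2.5$ and $\eps=0.8$. For $0.5<s<\sqrt\alpha\approx0.582$ and large $k$, detection is possible but conditionally hard. For $\sqrt\alpha<s<0.625$ it is easy.

\begin{remark}
It is known that $d_*=\eps^{-2}$ for $k=2$ \cite{MNS15}, for $k=3$ \cite{OAI26}, and for $k=4$ with $\eps$ small \cite{MSS23}. In these cases $s_*=\min\{\frac1{\lambda\eps^2},\sqrt\alpha,\lambda^{-1/2}\}$. We allow subsequences in the definition of strong detection because the second half of \eqref{eq-single} is proved in that form. The tests constructed in Section~\ref{sec-upper} work for all large $n$, and our lower bounds exclude every subsequence.
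\end{remark}

\begin{remark}\label{rmk-window}
A test for $A$ alone is a test for the pair, so the conclusion of Theorem~\ref{thm-comp} in turn implies Conjecture~\ref{conj}. The theorem does not cover $\lambda^{-1/2}\le s<\min\{\sqrt\alpha,\frac1{\lambda\eps^2}\}$, a range that is nonempty only for $\alpha^{-1}<\lambda<\eps^{-4}$. There we prove less. If Conjecture~\ref{conj} holds and $\eps^2\lambda(2s-s^2)<1$, then every subexponential test that strongly distinguishes $\Pb$ from $\Qb$ also strongly distinguishes correlated from independent \ER graphs with the same $\lambda$ and $s$.
\end{remark}

\subsection{Backgrounds and related works}

\textbf{Community detection.} A single block model can be detected efficiently above the Kesten--Stigum threshold $d\eps^2=1$. With many communities, inefficient detection is possible below it \cite{BMNN16,AS18}. Low-degree evidence for hardness in this range appears in \cite{HS17} and, up to degree $o(n/\log n)$, in \cite{BBK21}. The latter degree corresponds to the running times in Conjecture~\ref{conj}.

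\medskip\noindent\textbf{Correlated random graphs.} For correlated \ER graphs, statistical detection was studied in \cite{WXY23,DD23}. Feng \cite{Feng25} found the threshold $\min\{\sqrt\alpha,\lambda^{-1/2}\}$ at constant degree, which is the analogue of Theorem~\ref{thm-IT} for $\eps=0$. Tree counts detect correlation efficiently above $\sqrt\alpha$ \cite{MWXY24}, and low-degree polynomials fail below it \cite{DDL25}.

\medskip\noindent\textbf{Correlated stochastic block models.} Exact recovery at logarithmic degree is treated in \cite{GRS22}. At constant degree, the closest works are \cite{CDGL24} and \cite{Li25}. The latter derives hardness against $\Qt$, for large degree, from a strengthened low-degree conjecture. Above the Kesten--Stigum threshold the picture changes: for $k=2$, efficient tests against $\Qt$ exist slightly below $\sqrt\alpha$ \cite{CDGL25}.

\medskip\noindent\textbf{Low-degree tests and reductions.} Low-degree bounds have some rigorous consequences for restricted tests \cite{HKK26}, but general forms of the low-degree conjecture are false \cite{BHJK25,Mao26}. Reductions \cite{BBH18} instead rest on the hardness of one specific problem. We know of no earlier reduction that reaches Otter's threshold. Hirahara and Shimizu \cite{HS24} amplify the advantage of tests for planted clique. Nagda and Wein \cite{NW26} use the low-degree likelihood ratio within a reduction between weak and strong testing in Gaussian models. Our amplification is similar in spirit, but goes from vanishing error to error $\exp(-n^{1-\delta})$.

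\subsection{Our contributions}

\noindent(i) \emph{Revealing the common edges.} A direct second moment over labelings and permutations involves overlaps along whole orbits of a permutation. We instead reveal, in each graph, which edges are common. When $\lambda s^2<1$ these edges form small components, which can be matched in a great many ways. Only two overlaps remain, one for each graph, and they are nearly independent. This gives a conditional low-degree bound at degree $n^{1-\delta}$ up to the Kesten--Stigum threshold of one graph.

\medskip\noindent(ii) \emph{Amplifying an arbitrary test.} Given any test, we smooth it into a function $h$ and approximate $h$ by a polynomial $l$ of degree $D$, with error $e^{-\Omega(D)}$ in $L^4$ of the null. The low-degree bound applied to $l^2$ shows that $l$ is small under the planted law, whereas $h$ is not. So ``$h$ is far from $l$'' is a new test whose false positive probability is $e^{-\Omega(D)}$.

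\medskip\noindent(iii) \emph{An approximate reduction.} Two independent block models can be statistically distinguishable from a correlated pair, as Theorem~\ref{thm-gap}(3) shows. However, the two laws can be coupled so that they differ in only $n^{1-\delta}$ edges. The amplified test has so few false positives that we can try every modification of that size.

\subsection{Notations}

Throughout,
\[
d=\lambda s,\qquad c=\lambda s^2,\qquad b=d-c,
\]
except that $d$ is a free parameter in Lemmas~\ref{lem-two-one} and~\ref{lem-reverse}. Graphs on $[n]$ are identified with their edge sets, and $A[V]$ is the subgraph induced on $V$. A \emph{pseudoforest} is a graph with at most one cycle in each component. For $e=\{u,v\}$ we write $\omega_e(\sigma)=\omega(\sigma_u,\sigma_v)$, and similarly $w_e(\sigma)$. Note that $1-\eps\le w\le k$ and that $w(a,\cdot)$ has average $1$.

Fix the vertices $x_1,\dots,x_k\in\mathbb R^{k-1}$ of a regular simplex, scaled so that
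\[
\langle x_a,x_{a'}\rangle=\omega(a,a'),\qquad \sum_a x_a=0,\qquad \frac1k\sum_a x_ax_a^{\top}=\mathrm{Id}.
\]
We write $\mu\lhd\nu$ if $\mu$ is contiguous to $\nu$, that is, if events of vanishing $\nu$-probability have vanishing $\mu$-probability. ``With high probability'' is abbreviated to w.h.p. Constants may depend on the fixed parameters unless stated otherwise, and $n$ is always sufficiently large.

\subsection{Organization of this paper}

Section~\ref{sec-frame} states the reduction and deduces the main theorems. Section~\ref{sec-upper} constructs the tests for the positive results. Section~\ref{sec-red} proves the reduction. Three auxiliary lemmas are proved in the appendices.

\section{The reduction framework}\label{sec-frame}

A test $f$ outputs $1$ to accept the planted hypothesis, and $\size(f)$ is its circuit size. Tests may use random coins. The coins can always be fixed without increasing the sum of the two errors. If a hypothesis below holds along an infinite set of $n$, the conclusion holds along the same set. The following theorem is unconditional.

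\begin{thm}\label{thm-red}
Suppose that $s<\min\{\sqrt\alpha,\lambda^{-1/2}\}$ and $d<d'<\eps^{-2}$, and fix $t\in(0,1)$. There is $\delta>0$ with the following property. For every test $f$ with $\Qb(f=1)\to0$, there is a randomized test $T$ with $\size(T)\le\exp(n^{1-\delta})\size(f)$ such that
\[
\Gc(d')^{\otimes2}(T=1)\to0,\qquad \Sc(d')^{\otimes2}(T=1)\ge\frac{\Pb(f=1)-t}{1-t}-o(1).
\]
\end{thm}

We need two further lemmas. The first passes from two independent graphs to one.

\begin{lemma}\label{lem-two-one}
If $T$ strongly distinguishes $\Sc(d)^{\otimes2}$ from $\Gc(d)^{\otimes2}$, then a test of size $n^{O(1)}\size(T)$ strongly distinguishes $\Sc(d)$ from $\Gc(d)$.
\end{lemma}
\begin{proof}
Let $\xi^2$ be the sum of the errors of $T$ plus $1/n$. Let $g(G_1)$ be the probability that $T(G_1,G_2)=1$ for $G_2\sim\Gc(d)$.

Suppose first that $\{g\le\xi\}$ has $\Sc(d)$-probability at least $\xi$. By averaging, it contains a graph $G_1$ for which $T(G_1,\cdot)$ rejects $\Sc(d)$ with probability at most $\xi$. The test $T(G_1,\cdot)$ then has total error at most $2\xi$.

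Otherwise $g>\xi$ w.h.p.\ under $\Sc(d)$, while $g\le\xi/2$ w.h.p.\ under $\Gc(d)$ by Markov's inequality. Estimating $g$ from $n^2$ samples gives the required test.
\end{proof}

The second lemma compares the two nulls. It uses a consequence of reverse hypercontractivity \cite{MOS13}. Let $X$ have any product law, and obtain $Y$ by resampling each coordinate independently with probability $1-\rho>0$. If two sets have probability at least $p$, then $X$ lies in the first and $Y$ in the second with probability at least $p'(p,\rho)>0$.

\begin{lemma}\label{lem-reverse}
Assume Conjecture~\ref{conj}, and let $d<\eps^{-2}$. A subexponential test that accepts $\Sc(d)^{\otimes2}$ with probability $o(1)$ also accepts $\Gc(d)^{\otimes2}$ with probability $o(1)$.
\end{lemma}
\begin{proof}
Choose $\rho<1$ so that $\eps'=\eps/\rho$ satisfies $\eps'<1$ and $d\eps'^2<1$. Resample each edge indicator from $\operatorname{Ber}(d/n)$ with probability $1-\rho$. This preserves $\Gc(d)$ and maps the block model with parameter $\eps'$ to the one with parameter $\eps$. Let $g(G_1,G_2)$ be the probability that the test accepts the resampled pair. By Markov's inequality there is $\xi\to0$, with $\xi\ge1/n$, such that $g\le\xi$ w.h.p.\ for two independent block models with parameter $\eps'$.

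Suppose that the test accepts $\Gc(d)^{\otimes2}$ with probability at least $2p>0$ along a subsequence. The set of inputs accepted with probability at least $p$ then has measure at least $p$. Applying reverse hypercontractivity to this set and $\{g\le2\xi\}$ shows that $\Gc(d)^{\otimes2}(g\le2\xi)\to0$. Estimating $g$ from $n^3$ samples and applying Lemma~\ref{lem-two-one} now contradicts Conjecture~\ref{conj} at $(d,\eps')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-IT}]
Item (1) follows from \eqref{eq-single} if $d>d_*$, from \cite[Theorem~2.2]{CDGL24} if $s>\sqrt\alpha$, and from Proposition~\ref{prop-dense} if $c>1$.

For Item (2), choose $d'\in(d,d_*)$. If contiguity fails, then along a subsequence some test has $\Qb(f=1)\to0$ and $\Pb(f=1)\ge2t>0$. Theorem~\ref{thm-red} shows that $\Sc(d')^{\otimes2}$ is not contiguous to $\Gc(d')^{\otimes2}$. This contradicts \eqref{eq-single}, since contiguity is preserved under products of two factors.
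\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-comp} and Remark~\ref{rmk-window}]
Choose $d'\in(d,\eps^{-2})$. Theorem~\ref{thm-red} and Lemma~\ref{lem-two-one} turn a successful subexponential test for the pair into one for $\Sc(d')$ against $\Gc(d')$. This proves the first assertion. The second follows from the algorithm of \cite[Theorem~2.2]{CDGL24}, because $\min\{\sqrt\alpha,\frac1{\lambda\eps^2}\}\le\lambda^{-1/2}$ for the stated values of $\lambda$.

For the remark, take a graph of average degree $\lambda(2s-s^2)$. Give each edge to $A$ only, to $B$ only, or to both, with probabilities proportional to $1-s$, $1-s$ and $s$. Then relabel $B$ uniformly. This maps the block model to $\Pb$ and the \ER graph to a correlated \ER pair. Apply Lemma~\ref{lem-reverse}, ignoring the second input graph, to the event that the given test rejects the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-gap}]
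Items (1) and (3) are Propositions~\ref{prop-trees} and~\ref{prop-paths}. For Item (2), Lemma~\ref{lem-reverse} shows that a subexponential test that rejects $\Qt$ w.h.p.\ also rejects $\Qb$ w.h.p. Theorem~\ref{thm-comp} then applies.
\end{proof}

\section{Correlation detection via common subgraphs}\label{sec-upper}

\subsection{Dense subgraphs and trees}

The first test is a version of the densest subgraph test of \cite{DD23}.

\begin{proposition}\label{prop-dense}
If $c>1$, then $\Pb$ and $\Qb$ can be strongly distinguished.
\end{proposition}
\begin{proof}
Under $\Pb$, the graph $A\cap\pi^{-1}B$ has law $\Sc(c)$. Let $\rho>0$ solve $\rho=1-e^{-c\rho}$. By \cite[Theorems~3.1 and~3.5]{BJR07}, w.h.p.\ its giant component has $(\rho+o(1))n$ vertices and $(c\rho(1-\rho/2)+o(1))n$ edges. Since $c(1-\rho/2)>1$, there is $\eta>0$ such that w.h.p.\ $A$ and $B$ contain isomorphic subgraphs with at least $\eta n$ more edges than vertices.

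Under $\Qb$, w.h.p.\ $A$ has at most $dn$ edges, and hence at most $2^{dn}$ edge subsets. A subgraph with $v$ vertices and $j\ge v+\eta n$ edges embeds in $B$ with probability at most $n^v(d/n)^j\le(1+d)^{dn}n^{-\eta n}$. A union bound finishes the proof.
\end{proof}

The second test is the tree statistic of \cite{MWXY24}. Its behavior under $\Pb$ is known from \cite{CDGL24}, so only $\Qt$ needs attention.

\begin{proposition}\label{prop-trees}
If $s>\sqrt\alpha$ and $d\eps^2<1$, a polynomial-time test strongly distinguishes $\Pb$ from $\Qt$.
\end{proposition}
\begin{proof}
Let $\mathcal T$ be the set of unlabeled trees with $\aleph$ edges. For $H\in\mathcal T$, let $n_H$ be its number of copies in the complete graph. With $p=d/n$, put
\[
F_H(A)=n_H^{-1/2}\sum_{S\cong H}\prod_{e\in S}\frac{A_e-p}{\sqrt{p(1-p)}},\qquad
\Phi=s^{\aleph}\sum_{H\in\mathcal T}F_H(A)F_H(B),\qquad \Lambda=s^{2\aleph}|\mathcal T|.
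\]
By \cite[Proposition~3.2 and Lemma~3.5]{CDGL24}, if $\aleph\to\infty$ and $\aleph=o(\log n/\log\log n)$, then $\Lambda\to\infty$ and $\Phi/\Lambda\to1$ in $\Pb$-probability.

We claim that $\Eb_{\Sc(d)}[F_HF_{H'}]\to\mathbf 1_{\{H=H'\}}$ for fixed $\aleph$. Expand the product over pairs $S,S'$. Given $\sigma$, an edge in exactly one of them contributes $\omega_e(\sigma)$ times a constant of order $n^{-1/2}$. An edge in both contributes $w_e(\sigma)+O(1/n)$. There are three cases.
\begin{itemize}
\item If $S=S'$, the expectation is $1+o(1)$.
\item If $S\ne S'$ and $S\cup S'$ is a forest, some leaf edge of the union lies in only one tree. Averaging over the label of that leaf gives zero.
\item Otherwise the union has $v$ vertices and $j\ge v$ edges, of which $2(j-\aleph)$ lie in only one tree. All such pairs together contribute $O(n^{v-(\aleph+1)-(j-\aleph)})=O(1/n)$.
\end{itemize}
This proves the claim. If $\aleph$ grows slowly enough, it follows that
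\[
\Eb_{\Qt}[\Phi^2]=s^{2\aleph}\sum_{H,H'}\big(\Eb_{\Sc(d)}[F_HF_{H'}]\big)^2=(1+o(1))\Lambda.
\]
So the test $\Phi\ge\Lambda/2$ succeeds.

Finally, $F_H$ is a linear combination of counts of forests with at most $\aleph$ edges. By inclusion--exclusion these are polynomials in the counts of connected graphs with at most $\aleph$ edges. W.h.p.\ all degrees are at most $\log n$, and then the latter can be enumerated in time $n(\aleph\log n)^{O(\aleph)}$. For slowly growing $\aleph$, the whole computation takes polynomial time.
\end{proof}

\subsection{Colored paths}

\begin{proposition}\label{prop-paths}
If $\eps d>1$ and $k\ge k_0(\lambda,\eps,s)$, then $\Pb$ and $\Qt$ can be strongly distinguished.
\end{proposition}

We estimate the communities on most of each graph and use the estimates to color the remaining vertices. We then look for a long color sequence occurring in both graphs.

Fix $\zeta>0$ with $(1-\zeta)\eps d>1$. Let $V_0=\{1,\dots,\lfloor\zeta n\rfloor\}$, $V_1=[n]\setminus V_0$ and $n_0=n/k$. Sample a labeling of $V_1$ from its posterior law given $A[V_1]$ in the model $\Sc(d)$, and call its classes $S_1,\dots,S_k$. Obtain $S'_1,\dots,S'_k$ from $B[V_1]$ in the same way. The next lemma is proved in Appendix~\ref{app-A}.

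\begin{lemma}\label{lem-overlap}
There is $\theta>0$, independent of $k$, such that the following holds w.h.p.\ in each of the two graphs when $k$ is large. Every class and every true community has at most $n_0$ vertices in $V_1$, and every community shares at least $\theta n_0$ vertices with some class.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop-paths}]
Set
\[
\theta_1=(1-e^{-\eps d\theta})^2,\qquad \gamma=1-\exp\big(-(1-\eps)c\,\theta\theta_1\zeta^2/8\big),\qquad \ell=\Big\lfloor\frac{\log n}{2\log(1/\gamma)}\Big\rfloor.
\]
Choose an integer $r$ with $d^4/\sqrt r\le\gamma^5$. None of these depends on $k$, so we may assume $k\ge\max\{r^{r/2},8r/\theta\}$.

A word $\mathbf i\in[k]^\ell$ is \emph{separated} if any $r$ consecutive letters are distinct. It \emph{appears} in $A$ if $A[V_0]$ contains a path $u_1,\dots,u_\ell$ such that each $u_j$ has a neighbor in $S_{i_j}$. Appearance in $B$ is defined with the classes $S'_i$. The test accepts if, for some permutation $\psi$ of $[k]$, a separated word appears in $A$ and its image under $\psi$ appears in $B$.

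\medskip\noindent\emph{The null $\Qt$.} Condition on $A[V_1]$, the true labels on $V_1$ and the classes, assuming the conclusion of Lemma~\ref{lem-overlap}. Let $p(a,i)=\frac dn\sum_{v\in S_i}w(a,\sigma_v)$. The size bounds give
\[
\sum_ip(a,i)\le d,\qquad \frac1k\sum_ap(a,i)\le\frac dk.
\]
Since $d>1$, a first moment bound shows that $\mathbf i$ appears in $A$ with probability at most
\[
X_A(\mathbf i)=nd^{\ell}\,\Eb\prod_{j=1}^\ell p(a_j,i_j).
\]
Here $(a_j)$ is the stationary chain with transition matrix $w/k$. It keeps its state with probability $\eps$ and otherwise draws a uniform state. Clearly $\sum_{\mathbf i}X_A(\mathbf i)\le nd^{2\ell}$.

Now let $\mathbf i$ be separated, and condition on the times at which the chain draws a new state. These times cut the word into blocks with independent uniform states. A block of length $j<r$ contributes at most $d^j/k\le(d/\sqrt r)^j$. In a block of length $j\ge r$, any $r$ consecutive factors have product at most $(d/r)^r$, by the arithmetic--geometric mean inequality. Disjoint groups of $r$ factors cover at least half of the block, so it also contributes at most $(d/\sqrt r)^j$. Hence $X_A(\mathbf i)\le n(d^2/\sqrt r)^\ell$.

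The same bounds hold for $B$, which is independent of $A$. The acceptance probability is therefore at most $k!\,n^2(d^4/\sqrt r)^\ell+o(1)=o(1)$.

\medskip\noindent\emph{The planted law $\Pb$.} Let $V_*=V_0\cap\pi^{-1}(V_0)$. Condition on $\sigma$, $\pi$, all edges of $A$ and $\pi^{-1}B$ that avoid $V_*$, and the classes. This reveals nothing further about pairs that meet $V_*$.

For each community $a$, let $i(a)$ and $i'(a)$ be the indices of the classes that Lemma~\ref{lem-overlap} provides in $A$ and in $B$. Both maps are at most $(1/\theta)$-to-one. A greedy choice gives a set $\mathcal A$ of at least $\theta k/2$ communities on which both are injective. Choose $\psi$ with $\psi(i(a))=i'(a)$ for $a\in\mathcal A$.

Call a vertex $u\in V_*$ with label $a\in\mathcal A$ \emph{good} if $u$ has an $A$-neighbor in $S_{i(a)}$ and $\pi(u)$ has a $B$-neighbor in $S'_{i'(a)}$. Both events are increasing, so by Harris' inequality $u$ is good with probability at least $\theta_1$. Different vertices are good independently. Thus w.h.p.\ each community in $\mathcal A$ has at least $\theta_1\zeta^2n_0/2$ good vertices. The pairs inside $V_*$ are still unexposed, and each is a common edge independently with probability at least $(1-\eps)c/n$.

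Make $\lfloor n^{2/3}\rfloor$ successive attempts to build a path on $\ell$ good vertices. Start each attempt at an unused good vertex. At each step, look for a common edge to an unused good vertex whose community differs from those of the last $r-1$ vertices of the path. There are always at least $\theta\theta_1\zeta^2n/8$ candidates, and none of the relevant pairs has been examined. So each step succeeds with conditional probability at least $\gamma$, and each attempt with conditional probability at least $\gamma^\ell\ge n^{-1/2}$. W.h.p.\ some attempt succeeds, and then the test accepts.
\end{proof}

\section{Reduction to independent block models}\label{sec-red}

In this section we prove Theorem~\ref{thm-red}. Thus $c<1$ and $s^2<\alpha$. Put $b'=d'-c>b$, so that $(c+b')\eps^2<1$.

\subsection{Revealing the intersection graph}

\begin{defn}
Let $\beta>0$, and draw $\sigma$ and $\pi$ uniformly and independently. Given these, draw independent graphs
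\[
I\sim\Sc_\sigma(c),\qquad N\sim\Sc_\sigma(\beta),\qquad N'\sim\Sc_{\sigma\circ\pi^{-1}}(\beta),
\]
and put $I'=\pi I$. Let $\Mb_\beta$ be the law of $(I,N,I',N')$. Let $\Mb^0_\beta$ be the law obtained by replacing $(N,N')$ with an independent sample from $\Gc(\beta)^{\otimes2}$.
\end{defn}

Under $\Mb_b$,
\begin{equation}\label{eq-TV}
\text{the law of }(I\cup N,\,I'\cup N')\text{ is within total variation distance }o(1)\text{ of }\Pb.
\end{equation}
Indeed, given $\sigma$ and $\pi$, both are product laws over pairs $e$, with coordinates $(A_e,B_{\pi(e)})\in\{0,1\}^2$. The three nonzero values have probabilities of order $1/n$, which agree up to $O(n^{-2})$. The $\chi^2$-divergence is thus $O(n^{-3})$ for each coordinate and $O(1/n)$ in total.

Let $\nu_I$ be the law on $[k]^n$ proportional to $\prod_{e\in I}w_e(\sigma)$. Put $K=\log n/(20\log(4k))$. Up to isomorphism, there are at most $2(4k)^K=2n^{1/20}$ trees with at most $K$ vertices and with vertex labels in $[k]$. The next two lemmas are proved in Appendix~\ref{app-B}.

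\begin{lemma}\label{lem-typ}
We have $\Sc(c)\lhd\Gc(c)$. Moreover, there are $\delta_0\in(0,1/4]$ and $C_0<\infty$ such that $I\sim\Sc(c)$ has the following properties w.h.p.
\begin{enumerate}
\item[(a)] It is a pseudoforest with at most $\log n$ cycles, and its components have at most $\log^2n$ vertices.
\item[(b)] At most $n^{1-\delta_0}$ vertices lie outside tree components with at most $K$ vertices.
\item[(c)] $\sum_{u,v}\eps^{2\dist_I(u,v)}\le(\chi+o(1))n$, where $\chi=(1-c\eps^2)^{-1}$.
\item[(d)] The conditional law of $\sigma$ given $I$ is at most $C_0\nu_I$.
\end{enumerate}
\end{lemma}

We call such a graph $I$ \emph{typical}. The following lemma is the only step of the reduction that uses $s^2<\alpha$.

\begin{lemma}\label{lem-null}
Under $\Mb_b^0$, the law of $(I\cup N,I'\cup N')$ is contiguous to $\Qb$.
\end{lemma}

For the rest of the section, set
\[
m=\lceil n^{1-\delta_0}\log n\rceil,\qquad D=\lceil m\log^2n\rceil,\qquad \mu=\Gc(b')^{\otimes2},\qquad p=b'/n.
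\]
Write $y=(N,N')$. The functions $\phi_S(y)=\prod_{e\in S}(y_e-p)/\sqrt{p(1-p)}$, indexed by sets $S$ of coordinates of $y$, form an orthonormal basis of $L^2(\mu)$. Norms of functions of $y$ are taken with respect to $\mu$. The degree-$j$ part of a function $h$ is $h_j=\sum_{|S|=j}\hat h(S)\phi_S$.

\subsection{A conditional low-degree bound}

\begin{proposition}\label{prop-LD}
There is $C<\infty$ such that, for every typical $I$, every copy $I'$ of $I$ and every polynomial $g(y)$ of degree at most $2D$,
\[
\big|\Eb_{\Mb_{b'}}[g\mid I,I']\big|\le C\|g\|_2.
\]
\end{proposition}

\begin{proof}
All expectations are conditional on $(I,I')$. By Cauchy--Schwarz, it suffices to bound $\Sigma=\sum_{|S|\le2D}(\Eb\phi_S)^2$.

\medskip\noindent\emph{Step 1: passing to two overlaps.} We begin with the expansion used for one block model in \cite{BBK21}. Given the labels, a coordinate $e$ contributes $\eps\sqrt{p/(1-p)}\,\omega_e$ to the mean of $\phi_S$. Here $\omega_e$ is evaluated at $\sigma$ for a coordinate of $N$, and at $\sigma\circ\pi^{-1}$ for a coordinate of $N'$. Let $(\tilde\sigma,\tilde\pi)$ be an independent copy of $(\sigma,\pi)$, and put $\kappa=b'\eps^2/(1-p)$. Then
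\[
\Sigma=\sum_{|S|\le2D}(\kappa/n)^{|S|}\,\Eb\prod_{e\in S}\omega_e\tilde\omega_e.
\]
Every product of factors $\omega_e\tilde\omega_e$ has nonnegative expectation, since that expectation is a square. This remains true with repeated pairs and diagonal pairs $(u,u)$. Adding these terms gives
\begin{equation}\label{eq-exp}
\Sigma\le\Eb\exp_{\le2D}\big(\kappa|Z|^2/2\big),\qquad
Z=\frac1{\sqrt n}\Big(\sum_ux_{\sigma_u}x_{\tilde\sigma_u}^{\top},\ \sum_ux_{\sigma_u}x_{\tilde\sigma_{\tau u}}^{\top}\Big).
\end{equation}
Here $\exp_{\le2D}$ is the Taylor polynomial of the exponential, $|\cdot|$ is the Euclidean norm, and $\tau=\tilde\pi^{-1}\pi$.

Given $(I,I')$, the permutation $\pi$ is a uniform isomorphism from $I$ to $I'$, independent of $\sigma$. So $\tau$ is a uniform automorphism of $I$, independent of $\sigma$ and $\tilde\sigma$. The integrand in \eqref{eq-exp} is nonnegative. By property (d), at the cost of a factor $C_0^2$ we may therefore take $\sigma,\tilde\sigma\sim\nu_I$.

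\medskip\noindent\emph{Step 2: the conditional variance.} Under $\nu_I$, different components have independent labels, and the law is invariant under permutations of $[k]$. Hence $\Eb x_{\sigma_u}=0$ and $\Eb x_{\sigma_u}x_{\sigma_v}^{\top}=\Gamma_{uv}\mathrm{Id}$ with $|\Gamma_{uv}|\le1$. The number $\Gamma_{uv}$ vanishes across components, equals $\eps^{\dist_I(u,v)}$ within a tree component, and satisfies $\Gamma_{\tau u,\tau v}=\Gamma_{uv}$. By (a) and (c),
\begin{equation}\label{eq-Gamma}
\frac1n\sum_{u,v}\Gamma_{uv}^2\le\chi+o(1).
\end{equation}
The assumption $(c+b')\eps^2<1$ is equivalent to $b'\eps^2\chi<1$. Choose $\eta>0$ so that $\chi_1=(1+\eta)^2(\chi+3\eta)$ satisfies $b'\eps^2\chi_1<1$. The vector $Z$ has fixed dimension. So there is a fixed finite set $\mathcal N$ of unit vectors with $|z|\le(1+\eta)\max_{\mathbf u\in\mathcal N}\langle z,\mathbf u\rangle$ for all $z$.

Fix $\mathbf u=(U,V)\in\mathcal N$, where $U$ and $V$ are matrices, and put $z_u=Ux_{\tilde\sigma_u}+Vx_{\tilde\sigma_{\tau u}}$. Then $\langle Z,\mathbf u\rangle=n^{-1/2}\sum_u\langle x_{\sigma_u},z_u\rangle$. Given $(\tilde\sigma,\tau)$, this is a sum of independent centered terms, one for each component. Each term is $O(n^{-1/2}\log^2n)$, and the total variance is
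\[
\mathsf V=\frac1n\sum_{u,v}\Gamma_{uv}\langle z_u,z_v\rangle.
\]
Averaging over $\tilde\sigma$ and using $|U|^2+|V|^2=1$ gives
\begin{equation}\label{eq-V}
\Eb[\mathsf V\mid\tau]=\frac1n\sum_{u,v}\Gamma_{uv}^2+\frac{\langle U,V\rangle}n\sum_{u,v}\Gamma_{uv}(\Gamma_{u,\tau v}+\Gamma_{\tau u,v}).
\end{equation}
Only components that $\tau$ maps to themselves contribute to the last sum. Let $J$ be their number.

By (b), the components fall into $M\le2n^{1-\delta_0}$ isomorphism classes, and $\tau$ permutes each class uniformly and independently. The number $X$ of fixed points of a uniform permutation satisfies $\Eb\binom Xj\le1/j!$. It follows that $\Pr(J\ge j)\le\Eb\binom Jj\le M^j/j!$. For $j=\lceil n/\log^5n\rceil$, this is at most $e^{-j}$. When $J<j$, property (a) shows that the last term of \eqref{eq-V} is $o(1)$.

Changing $\tilde\sigma$ on one component changes $z$ on at most two components, and so changes $n\mathsf V$ by $O(\log^4n)$. McDiarmid's inequality and \eqref{eq-Gamma} now show that the event
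\[
\mathcal B=\{\mathsf V>\chi+2\eta\text{ for some }\mathbf u\in\mathcal N\}
\]
has probability $\exp(-\Omega(n/\log^8n))$.

\medskip\noindent\emph{Step 3: integrating the tail.} The event $\mathcal B$ depends only on $(\tilde\sigma,\tau)$. Bernstein's inequality and a union bound over $\mathcal N$ give
\[
\Pr(|Z|\ge\xi,\ \mathcal B^c)\le|\mathcal N|\exp\big(-\xi^2/(2\chi_1)\big)\qquad\text{for }0\le\xi\le\xi_0:=\sqrt n/\log^3n.
\]
Since $\kappa\chi_1$ is bounded away from $1$ from below, the event $\mathcal B^c\cap\{|Z|\le\xi_0\}$ contributes $O(1)$ to \eqref{eq-exp}. Its complement has probability $\exp(-\Omega(n/\log^8n))$. As $|Z|^2=O(n)$ always, the integrand is at most $\exp(O(D\log n))$, so the complement contributes $o(1)$.
\end{proof}

\subsection{Amplifying an arbitrary test}

Truncating the Fourier expansion approximates a smoothed function in $L^2$. We need an approximation in $L^4$, with constants that do not deteriorate as $p\to0$. We obtain it by analytic continuation in the noise parameter. The change of variable is of the kind used in Barvinok's interpolation method \cite{Bar16}; see \cite{EI20} for conformal maps in $L^q$ estimates on the cube.

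\begin{lemma}\label{lem-approx}
For every $r\in(0,1)$ there are $\vartheta\in(0,1)$, $C<\infty$ and numbers $a_{j,D}\in[0,1]$, depending only on $r,j,D$, with the following property. If $0\le h\le1$ and $\|h_j\|_2\le r^j$ for all $j$, then $l=\sum_{j\le D}a_{j,D}h_j$ satisfies $\|h-l\|_4\le C\vartheta^D$. The constants $\vartheta$ and $C$ depend only on $r$.
\end{lemma}

\begin{proof}
For each $y$, consider the polynomial $H_y(z)=\sum_jz^jh_j(y)$. For $z\in[0,1]$, this is the mean of $h$ after each coordinate of $y$ is resampled with probability $1-z$. So $|H_y|\le1$ on $[0,1]$. Put $R=r^{-1/2}$ and $M(y)=1+\sum_jR^j|h_j(y)|$. Then $|H_y(z)|\le M(y)$ for $|z|\le R$, and $\|M\|_2\le1+(1-\sqrt r)^{-1}$.

Let $\Psi$ be the harmonic function on $\{|z|<R\}\setminus[0,1]$ with boundary values $0$ on the segment and $1$ on the circle. It is continuous on the closed disc. Since $\log|H_y|$ is subharmonic, the maximum principle gives $|H_y|\le M(y)^{\Psi}$. Choose $a=a(r)>0$ so that the closed $2a$-neighborhood of $[0,1]$ lies in the disc and $\Psi\le1/2$ there. On this neighborhood, $|H_y|\le M(y)^{1/2}$.

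Define
\[
\varphi(z)=-a\log(1-z),\qquad z_0=1-e^{-1/a},\qquad z_1=1-\tfrac12e^{-1/a}.
\]
Then $\varphi(0)=0$ and $\varphi(z_0)=1$. For $|z|\le z_1$ we have $|\operatorname{Im}\varphi(z)|\le a\pi/2$ and $-a\log2\le\operatorname{Re}\varphi(z)\le1+a\log2$. So $\varphi(z)$ lies in the neighborhood above.

Write $H_y(\varphi(z))=\sum_iF_i(y)z^i$. Cauchy's estimate gives $|F_i(y)|\le M(y)^{1/2}z_1^{-i}$. Put $l=\sum_{i\le D}z_0^iF_i$ and $\vartheta=z_0/z_1$. Since $h(y)=H_y(\varphi(z_0))$,
\[
|h(y)-l(y)|\le M(y)^{1/2}\,\vartheta^{D}/(1-\vartheta).
\]
Taking $L^4$ norms gives the claimed bound. Finally, the coefficient of $h_j$ in $l$ is the degree-$D$ Taylor polynomial of $\varphi^j$ evaluated at $z_0$. It vanishes for $j>D$. It lies in $[0,1]$ because $\varphi$ has nonnegative coefficients and $\varphi(z_0)=1$.
\end{proof}

\begin{proposition}\label{prop-amp}
Let $f$ and $t$ be as in Theorem~\ref{thm-red}. There is a deterministic test $F(I,N,I',N')$ of size $n^{O(D)}\size(f)$ such that:
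\begin{enumerate}
\item[(1)] for every two graphs $I,I'$ on $[n]$, we have $\mu\{(N,N'):F(I,N,I',N')=1\}\le e^{-\Omega(D)}$, uniformly in $I,I'$;
\item[(2)] $\Mb_{b'}(F=1)\ge(\Pb(f=1)-t)/(1-t)-o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $I$ and $I'$. Given $y=(N,N')$, keep each of its edges independently with probability $b/b'$, obtaining $(N_-,N'_-)$. Define
\[
h(y)=\Pr\big(f(I\cup N_-,\,I'\cup N'_-)=1\big).
\]
Averaging over this thinning maps the standardized $\operatorname{Ber}(b/n)$ variable to the standardized $\operatorname{Ber}(b'/n)$ variable times
\[
\Big(\frac b{b'}\cdot\frac{1-b'/n}{1-b/n}\Big)^{1/2}\le r:=\sqrt{b/b'}.
\]
Expanding the acceptance probability of $f$ in the orthonormal basis for $\Gc(b)^{\otimes2}$ therefore gives $\|h_j\|_2\le r^j$. Let $l$ be the polynomial from Lemma~\ref{lem-approx}. The test $F$ computes $|h(y)-l(y)|$ with error less than $t/8$, and accepts if the result is at least $3t/8$.

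\medskip\noindent\emph{Size.} There are $n^{O(D)}$ sets $S$ with $|S|\le D$, and $|\phi_S|\le n^D$ for each of them. The value $h(y)$ and the coefficients $\hat h(S)$ are expectations that can be sampled with one call to $f$ each. By Hoeffding's inequality, $n^{O(D)}$ samples give the required accuracy with failure probability at most $2^{-n^3}$. There are at most $2^{2n^2}$ inputs $(I,N,I',N')$, so one choice of coins works for all of them.

\medskip\noindent\emph{Item (1).} If $F$ accepts, then $|h-l|\ge t/4$. By Markov's inequality this has $\mu$-probability at most $(4C\vartheta^D/t)^4$.

\medskip\noindent\emph{Item (2).} Let $q(I,I')=\Eb_\mu h$. Its mean is the probability that $f$ accepts $(I\cup N,I'\cup N')$ under $\Mb^0_b$, which tends to zero by Lemma~\ref{lem-null}. Since $0\le h\le1$, we have $\|h\|_4\le q^{1/4}$. For typical $I$, Proposition~\ref{prop-LD} applied to $l^2$ yields
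\[
\Eb_{\Mb_{b'}}[l^2\mid I,I']\le C\|l\|_4^2\le C\big(q^{1/4}+C\vartheta^D\big)^2.
\]
Hence $l\to0$ in $\Mb_{b'}$-probability. On the other hand, thinning maps $\Mb_{b'}$ to $\Mb_b$, so \eqref{eq-TV} gives $\Eb_{\Mb_{b'}}h=\Pb(f=1)+o(1)$. The test accepts when $h\ge t$ and $|l|\le t/2$. The result follows from $\Pr(h\ge t)\ge(\Eb h-t)/(1-t)$.
\end{proof}

\subsection{Coupling with independent graphs}

The \emph{distance} between two quadruples of graphs on $[n]$ is the total number of edge indicators in which they differ. Let $\mathbb L$ be the law of $(I,N)$ under $\Mb_{b'}$.

\begin{lemma}\label{lem-couple}
The laws $\mathbb L^{\otimes2}$ and $\Mb_{b'}$ can be coupled so that their samples are within distance $m$ w.h.p.
\end{lemma}

\begin{proof}
Take independent samples $(I_1,N_1)$ and $(I_2,N_2)$ from $\mathbb L$, with labelings $\sigma^1$ and $\sigma^2$. For a tree $H$ with vertex labels in $[k]$, let $X_H^i$ count the components of $I_i$ that admit a label-preserving isomorphism to $H$.

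Generate $I_i$ from its labels and one independent uniform variable for each pair. Changing one edge or one label changes $X_H^i$ by at most $2$. Resampling a uniform variable changes an edge with probability $O(1/n)$. Resampling a label changes a number of edges with bounded second moment. The Efron--Stein inequality therefore gives $\operatorname{Var}X_H^i=O(n)$, uniformly in $H$. Summing over trees with at most $K$ vertices,
\[
\Eb\sum_HK\,|X_H^1-X_H^2|=O(n^{0.55}\log n).
\]

Match as many of these small components of $I_1$ and $I_2$ as possible by label-preserving isomorphisms. Extend the matching to a permutation $\pi_0$ of $[n]$, chosen as a function of $(\sigma^1,I_1,\sigma^2,I_2)$. Let $W$ be the set of vertices in unmatched components of $I_2$. By the last display and Lemma~\ref{lem-typ}(b), $|W|\le2n^{1-\delta_0}$ w.h.p.

Put $I'=\pi_0I_1$ and $\sigma'=\sigma^1\circ\pi_0^{-1}$, so that $\sigma'=\sigma^2$ outside $W$. Let $N'$ agree with $N_2$ on pairs avoiding $W$, and sample its other pairs afresh according to $\Sc_{\sigma'}(b')$. Given $(\sigma^1,I_1,N_1,\sigma^2,I_2)$, the graph $N'$ has law $\Sc_{\sigma'}(b')$. When $I_1$ and $I_2$ are pseudoforests, $I'$ and $I_2$ differ in at most $2|W|$ edges. The conditional expectation of the number of differences between $N'$ and $N_2$ is $O(|W|)$. So the total number of differences is at most $m$ w.h.p.

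Finally, apply one independent uniform permutation $\pi_1$ to each of $I_2,N_2,I',N'$. This preserves the distance and the law of $(I_1,N_1,I_2,N_2)$. The permutation $\pi_1\pi_0$ is uniform and independent of $(\sigma^1,I_1,N_1)$, so $(I_1,N_1,\pi_1I',\pi_1N')$ has law $\Mb_{b'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-red}]
Given $(G_1,G_2)$, split each $G_i$ into two graphs by placing each edge independently in the first with probability $c/d'$, and otherwise in the second. Call the resulting quadruple $\hat Y$. The test $T$ accepts if the test $F$ of Proposition~\ref{prop-amp} accepts some quadruple within distance $2m$ of $\hat Y$. Its size is $n^{O(m+D)}\size(f)\le\exp(n^{1-\delta_0/2})\size(f)$.

The two parts of $G_i$ are disjoint, so they are not exactly independent given the labels. For each pair of vertices, however, their joint law is within $O(n^{-2})$ of the product of its marginals. Thus $\hat Y$ can be coupled, at expected distance $O(1)$, with a quadruple $Y$ whose law is $\mathbb L^{\otimes2}$ in the planted case and $(\Gc(c)\otimes\Gc(b'))^{\otimes2}$ in the null case.

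In the planted case, Lemma~\ref{lem-couple} places a sample of $\Mb_{b'}$ within distance $2m$ of $\hat Y$ w.h.p. The lower bound on the acceptance probability follows from Proposition~\ref{prop-amp}(2).

In the null case, outside an event of probability $o(1)$, acceptance implies that $F(Y\oplus\Delta)=1$ for some set $\Delta$ of at most $3m$ coordinates. Here $Y\oplus\Delta$ is $Y$ with these coordinates flipped. There are $n^{O(m)}$ such sets. Flipping one coordinate changes the probability of a configuration by a factor of at most $n^2$. By Proposition~\ref{prop-amp}(1),
\[
\Gc(d')^{\otimes2}(T=1)\le n^{O(m)}\Pr(F(Y)=1)+o(1)\le n^{O(m)}e^{-\Omega(m\log^2n)}+o(1)=o(1).\qedhere
\]
\end{proof}

\appendix

\section{Supplementary proofs in Section~\ref{sec-upper}}\label{app-A}

\subsection{Proof of Lemma~\ref{lem-overlap}}

W.h.p.\ every community has $(1-\zeta+o(1))n_0$ vertices in $V_1$; condition on such a labeling $\sigma$. Write $A[V_1]$ as a union of two independent graphs. The first, $G_0$, contains each pair with probability $(1-\eps)d/n$. The second, $G_1$, contains only pairs within communities, each with probability $(1+o(1))\eps d/n_0\le2d/n_0$.

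Within each community, $G_1$ is an \ER graph whose mean degree tends to $(1-\zeta)\eps d>1$. So for some $\eta\in(0,1)$ independent of $k$, w.h.p.\ its giant component has at least $\eta n_0$ more edges than vertices. Call $W\subset V_1$ \emph{dense} if $|W|\le n_0$ and $A[W]$ has at least $|W|+\eta n_0$ edges. Then w.h.p.\ every community contains a dense set. We claim that for a suitable $\theta$ and large $k$,
\begin{equation}\label{eq-dense}
\text{w.h.p.\ every dense set has at least $\theta n_0$ vertices in one community.}
\end{equation}

This implies the lemma. Indeed, the true labeling of $V_1$ and the posterior sample are exchangeable given $A[V_1]$. So w.h.p.\ each class has at most $n_0$ vertices and contains a dense set. By \eqref{eq-dense}, it shares $\theta n_0$ vertices with some community. Exchanging the two labelings once more gives the conclusion.

To prove \eqref{eq-dense}, put $\eta'=\eta/5$. For small $u/n_0$, the expected number of $u$-sets in a given community that span more than $(1+\eta')u$ edges of $G_1$ is at most
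\[
\big[(en_0/u)(edu/n_0)^{1+\eta'}\big]^u.
\]
For a small $\theta=\theta(d,\eta)$, the sum over $1\le u\le\theta n_0$ is $o(1)$. We may therefore assume that no such set exists. We may also assume that $G_1$ has $o(n)$ cycles of length less than $1/\eta'$.

Suppose that a dense set $W$ has fewer than $\theta n_0$ vertices in every community. Let $j$ be the number of components of $G_1[W]$. A component with $u$ vertices has at most $\eta'u+1$ edges beyond a spanning tree. This is at most $2\eta'u$ if $u\ge1/\eta'$, and the smaller components have $o(n)$ such edges in total. So $G_1[W]$ has at most $|W|-j+\eta n_0/2$ edges. It follows that $G_0[W]$ has at least $j'=\lceil j+\eta n_0/2\rceil$ edges.

We count spanning forests of $G_1[W]$ by choosing their roots, their plane shapes and then their remaining vertices. For given $v\le n_0$ and $j$, the expected number of forests in $G_1$ with $v$ vertices and $j$ trees is at most
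\[
\binom nj4^v(2d)^v\le k^je^{n_0}(8d)^{n_0}.
\]
Independently, $G_0$ has at least $j'$ edges in a given set of at most $n_0$ vertices with probability at most $(edn_0/(kj'))^{j'}\le e^{dn_0}k^{-j'}$. The probability that $W$ exists is thus at most
\[
n^2\big(8d\,e^{d+1}k^{-\eta/2}\big)^{n_0}+o(1),
\]
which tends to zero for large $k$. \qed

\section{Supplementary proofs in Section~\ref{sec-red}}\label{app-B}

\subsection{Proof of Lemma~\ref{lem-typ}}

For uniform labels, the product of $w$ over the edges of a forest has mean $1$. Each further edge contributes a factor of at most $k$. So under $\Sc(c)$ the expected number of cycles is at most $k\sum_jc^j<\infty$. A component with more edges than vertices contains a path together with two extra edges, each joining an endpoint to a vertex of the path. The expected number of these is at most $\sum_vv^2n^v(c/n)^{v-1}(kc/n)^2=O(1/n)$. Hence $I$ is a pseudoforest w.h.p., and its number of cycles is tight.

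Put $X=\sum_ux_{\sigma_u}$, so that $\sum_e\omega_e(\sigma)=(|X|^2-n(k-1))/2$. For a graph $I$ with at most $n$ edges, uniformly in $\sigma$,
\begin{equation}\label{eq-LR}
\frac{\Sc_\sigma(c)(I)}{\Gc(c)(I)}=\prod_{e\in I}w_e\prod_{e\notin I}\Big(1-\frac{c\eps\,\omega_e}{n-c}\Big)=\prod_{e\in I}w_e\cdot\exp\Big(-\frac{c\eps|X|^2}{2(n-c)}+O(1)\Big).
\end{equation}
Averaging over $\sigma$ bounds the likelihood ratio of a pseudoforest with $j$ cycles by $O(k^j)$. The likelihood ratio is therefore tight under $\Sc(c)$, which proves $\Sc(c)\lhd\Gc(c)$.

It now suffices to check (a)--(c) under $\Gc(c)$. The component of a given vertex has more than $j$ vertices with probability at most $e^{-\iota j}$, where $\iota=c-1-\log c>0$. Together with the bounds on cycles and Markov's inequality, this gives (a) and (b).

Let $W_j$ be the number of directed self-avoiding paths with $j$ edges. We have $\Eb W_j\le nc^j$ for all $j$. For fixed $j$ we have $\Eb W_j\sim nc^j$ and $\operatorname{Var}W_j=O(n)$. So for each $z\in(0,1]$, w.h.p.
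\[
\sum_{u,v\text{ connected}}z^{\dist_I(u,v)}\le\sum_jz^jW_j\le\Big(\frac1{1-cz}+o(1)\Big)n.
\]
Taking $z=\eps^2$ gives (c).

Taking $z=1$ shows that the squares of the component sizes sum to $O(n)$. Then $\Eb_{\nu_I}|X|^2=O(n)$, since the components contribute independent centered terms. By \eqref{eq-LR}, the posterior law of $\sigma$ is $\nu_I$ reweighted by a factor that is bounded above. By Jensen's inequality the $\nu_I$-mean of this factor is bounded below. This proves (d). \qed

\subsection{Proof of Lemma~\ref{lem-null}}

Since $\Sc(c)\lhd\Gc(c)$, we may replace $I$ by a sample from $\Gc(c)$. As in \eqref{eq-TV}, the resulting pair is within total variation distance $o(1)$ of the correlated \ER law $\Pb_0$, which is $\Pb$ with $\eps=0$. It remains to show that $\Pb_0\lhd\Qb$. The argument is Feng's \cite{Feng25}, based on the orbit decomposition of \cite{WXY23}. We include it because we need contiguity, and so truncate to pseudoforests where \cite{Feng25} truncates to forests.

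Let $L$ be the likelihood ratio of one correlated pair of edge indicators with respect to $\operatorname{Ber}(d/n)^{\otimes2}$. Then $L(1,1)=sn/d$. As a kernel on $L^2(\operatorname{Ber}(d/n))$, it has eigenvalues $1$ and $\varrho=(s-d/n)/(1-d/n)\in[0,s]$. Put $L_\pi=\prod_eL(A_e,B_{\pi(e)})$. Let $\mathcal E_\pi$ be the event that $A\cap\pi^{-1}B$ is a pseudoforest. Since $c<1$, this holds w.h.p.\ for the true permutation. By Cauchy--Schwarz, it suffices to bound the second moment of $\bar L=\Eb_\pi[L_\pi\mathbf 1_{\mathcal E_\pi}]$ under $\Qb$.

Fix $\pi$ and $\pi'$, and let $\tau=\pi'^{-1}\pi$ act on pairs of vertices. Under $\Qb$, the product $L_\pi L_{\pi'}$ splits into independent factors, one for each orbit $O$ of $\tau$. The mean of this factor is the trace of the $2|O|$-th power of the kernel, namely $1+\varrho^{2|O|}$. Call $O$ \emph{full} if $O\subset A\cap\pi^{-1}B$. The full configuration contributes exactly $s^{2|O|}$ to this mean, so all other configurations together contribute at most $1$.

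On $\mathcal E_\pi$, the union of the full orbits is a $\tau$-invariant pseudoforest. Summing over its possible values $H$, and then averaging over $\tau$, gives
\[
\Eb_\Qb[\bar L^2]\le\sum_{H\text{ pseudoforest on }[n]}s^{2|E(H)|}\,\frac{|\operatorname{Aut}(H)|}{n!}\le\prod_{C}\frac1{1-s^{2|E(C)|}}.
\]
The last step holds because each isomorphism class on $[n]$ has $n!/|\operatorname{Aut}(H)|$ members. The product is over unlabeled connected graphs $C$ with at least one edge and at most one cycle. Each such graph is a tree or a tree plus one edge, so there are $\alpha^{-j+o(j)}$ of them with $j$ edges. The product converges because $s^2<\alpha$. \qed

\end{document}
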